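# The Query Complexity of Comparing Distributions with Conditional Samples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that testing whether two unknown distributions on $[N]$ are equal or $\varepsilon$-far takes $\Theta(\log\log N/\varepsilon+1/\varepsilon^2)$ conditional samples, with no hidden logarithmic factors. We also determine the complexity of tolerant testing and of distance estimation, up to a factor polylogarithmic in the accuracy and independent of $N$. We give $\tilde O(1/\varepsilon^2)$-query algorithms for tolerant identity testing and for monotonicity testing, answering two questions of Narayanan. Finally, we show that near-optimal equivalence testers need $\Omega(\log\log N/\log\log\log N)$ rounds of adaptivity.

## 1. Introduction

A conditional query to a distribution $p$ on $[N]$ specifies a set $S$ and receives a sample from $p$ conditioned on $S$ [CFGM16, CRS15]. Queries may be adaptive. Write $d(p,q)$ for total variation distance.

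*Equivalence testing* is the task of distinguishing $p=q$ from $d(p,q)\ge\varepsilon$ when both distributions are unknown. In *identity testing*, $q$ is given explicitly. Throughout, $N\ge4$, $\log$ is base 2, and algorithms must succeed with probability $2/3$.

### Previous and new bounds

| Problem | Best previous upper bound | This paper |
|---|---|---|
| Equivalence | $\tilde O(\log\log N/\varepsilon+\varepsilon^{-5})$ [AFL26] | $\Theta(\log\log N/\varepsilon+\varepsilon^{-2})$ |
| $d(p,q)\pm\varepsilon$, both unknown | $\tilde O(\log\log N/\varepsilon^2+\varepsilon^{-7})$ [AFL26] | $O(\varepsilon^{-2}(\log\log N+\log^3\frac1\varepsilon))$ |
| $d(p,q)\pm\varepsilon$, $q$ known | $\tilde O(\varepsilon^{-4})$ [Nar20] | $O(\varepsilon^{-2}\log^3\frac1\varepsilon)$ |
| Identity | $\tilde O(\varepsilon^{-2})$ [FJOPS15] | $\Theta(\varepsilon^{-2})$ |
| Monotonicity | $\tilde O(\varepsilon^{-4})$ [Nar20] | $O(\varepsilon^{-2}\log^2\frac1\varepsilon)$ |

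The known lower bounds were $\Omega(\varepsilon^{-2})$ for all five problems [CRS15, Can15] and $\tilde\Omega(\log\log N)$ for the first two [CCK24], improving on [ACK18]. The latter loses triple-logarithmic factors and does not grow as $\varepsilon$ shrinks.

**Theorem 1.** For all $N$ and $0<\varepsilon\le1/10$, the query complexity of equivalence testing is
$$\Theta\!\left(\frac{\log\log N}{\varepsilon}+\frac1{\varepsilon^2}\right).$$
The worst-case query complexity of identity testing is $\Theta(1/\varepsilon^2)$.

**Theorem 2.** Let $0\le\varepsilon_1<\varepsilon_2\le1$ and $\Delta=\varepsilon_2-\varepsilon_1$. Consider distinguishing $d(p,q)\le\varepsilon_1$ from $d(p,q)\ge\varepsilon_2$.

**(a)** This can be done with
$$O\!\left(\frac{\varepsilon_2\log\log N+\log^3(2/\Delta)}{\Delta^2}\right)$$
queries. The distance can be estimated to within $\pm\varepsilon$ with $O((\log\log N+\log^3(2/\varepsilon))/\varepsilon^2)$ queries. If $q$ is known, the $\log\log N$ term can be dropped from both bounds.

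**(b)** Suppose $\varepsilon_2\le1/10$. Then $\Omega(1/\Delta^2)$ queries are necessary, even if $q$ is known. If both distributions are unknown and $\Delta\ge(\log N)^{-1/20}$, then $\Omega(\varepsilon_2\log\log N/\Delta^2)$ queries are necessary.

When $\Delta<(\log N)^{-1/20}$ we have $\log\log N=O(\log(1/\Delta))$. So for $\varepsilon_2\le 1/10$ the bounds always match within a factor $O(\log^3(1/\Delta))$. They match within a constant when $\varepsilon_2\log\log N\ge\log^3(1/\Delta)$. Taking $\varepsilon_2=1/10$ and $\Delta=3\varepsilon$ gives the corresponding lower bounds for distance estimation.

**Theorem 3.** One can test whether $p(1)\ge\dots\ge p(N)$ or $p$ is $\varepsilon$-far from every such distribution with $O(\varepsilon^{-2}\log^2(2/\varepsilon))$ queries. Every query set is $[N]$ or a pair.

Narayanan [Nar20] asked whether tolerant identity testing and monotonicity testing are possible with $\tilde O(\varepsilon^{-2})$ queries. Theorems 2 and 3 answer both questions. For monotonicity with pair queries, the previous bound was $\tilde O(\log^2N/\varepsilon^3+\log N/\varepsilon^4)$; see [Nar20, Table 1].

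**Theorem 4.** An equivalence tester for $\varepsilon=1/10$ that makes its queries in $k$ batches needs $\Omega((\log N)^{1/(10k)})$ queries.

Kamath [Kam26] asked how many rounds of adaptivity are needed to reach $\tilde O(\log\log N)$ queries. By Theorem 4, $\Omega(\log\log N/\log\log\log N)$ rounds are needed, which is within a triple-logarithmic factor of the optimal number of queries.

### Ideas and credit

The comparison algorithms rest on an exact identity $p(x)=c(x)/r(x)$. Here $c(x)$ is the bias of a coin that costs two queries to flip. The denominator $r(x)$ is the expected position of $x$ when the domain is sampled *without replacement*. Sampling without replacement from a random subset of the right density estimates $r(x)$ with no bias, constant relative variance and constant expected cost.

For the lower bound, Jensen's inequality lets us replace all unseen weights by their means. After this step, an arbitrary conditional query can be simulated by one comparison in a search game.

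Several ingredients come from earlier work.

- Comparing a point with a random set whose density is found by binary search is from [FJOPS15, AFL26].
- We use Levin's work-investment strategy (see [BRY14]).
- We use multilevel Monte Carlo [Gil08], which [PTXZ26] applied to distance estimation with prefix queries.
- Each block of our hard instance adapts the hidden-scale construction of [ACK18, CCK24].
- Level sets [BRY14] and two-step paths [DGL+99] are familiar from monotonicity testing of functions.

Our algorithms never query a set of mass zero, and our hard instances have full support. The results therefore do not depend on how such queries are answered.

## 2. Estimating the mass of a point

For $p(x)>0$ define
$$r(x)=1+\sum_{y\ne x}\frac{p(y)}{p(x)+p(y)}\in[1,N],\qquad c(x)=p(x)\,r(x).\tag{1}$$
Set $c(x)=0$ if $p(x)=0$. We write $c_p,r_p$ when the distribution needs to be named.

Draw $y\sim p$, query $\{x,y\}$, and call the outcome heads if $x$ is returned. This *coin of $x$* has heads probability exactly $c(x)$.

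**Lemma 5.** For $t>0$ and $m\ge1$,
$$\Pr_{x\sim p}[c(x)\le t]\le2t,\qquad \mathbb E_{x\sim p}\min\{1/c(x),m\}\le1+2\ln m .$$

*Proof.* Let $x^*$ be a heaviest point with $c(x^*)\le t$, if there is one. Every $y$ with $p(y)\le p(x^*)$ contributes at least $p(y)/2$ to $c(x^*)$. This gives the first bound. The expectation is then at most $1+\int_1^m(2/s)\,ds$. ∎

**Lemma 6.** Let $\delta,\eta,\kappa\in(0,1/2)$. A coin of bias $c$ has an estimator $\hat c\in\{0\}\cup[\kappa/3,1]$ that uses $O(\delta^{-2}\log(1/\eta)\min\{1/c,1/\kappa\})$ flips in expectation. With probability $1-\eta$, either $\hat c\in(1\pm\delta)c$, or $\hat c=0$ and $c<\kappa$.

*Proof.* Let $k=\lceil C\delta^{-2}\log(1/\eta)\rceil$ for a large constant $C$, and let $\tau$ be the time of the $k$th head. Output $k/\tau$ if $\tau\le\lceil2k/\kappa\rceil$. Otherwise stop at that limit and output 0. For $c>0$ we have $\mathbb E\tau=k/c$, and Chernoff bounds give $k/\tau\in(1\pm\delta)c$ with probability $1-\eta$. On that event, $c\ge\kappa$ implies $\tau\le2k/\kappa$. ∎

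We call $\kappa$ the *threshold* of this estimator.

To estimate $r(x)$, fix $\alpha\in(0,1]$ and run the following experiment.

> Put each point of $[N]$, including $x$, in a set $A$ independently with probability $\alpha$. Query $A\cup\{x\}$, delete the answer from the query set, and repeat until $x$ is returned. Let $Z$ be the number of answers that lie in $A$.

The experiment uses at most $Z+1$ queries. Whether $Z>0$ is known after the first query.

**Lemma 7.** Let $p(x)>0$ and $\lambda=\alpha r(x)$. Then $\mathbb EZ=\lambda$ and $\operatorname{Var}Z\le\lambda+\lambda^2$. The function $g(\alpha)=\Pr[Z>0]$ is nondecreasing, and $\lambda/(1+2\lambda)\le g(\alpha)\le\lambda$.

*Proof.* Let $E_y$ be independent exponential variables with rates $p(y)$. Sampling without replacement lists a set in increasing order of $E_y$. So $Z$ has the law of
$$\sum_y\mathbf 1[y\in A]\,\mathbf 1[E_y\le E_x].$$
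This gives the mean and the monotonicity of $g$.

For distinct $y,y'\ne x$, put $s=p(y)/p(x)$ and $t=p(y')/p(x)$. Then
$$\Pr[E_y,E_{y'}\le E_x]=1-\frac1{1+s}-\frac1{1+t}+\frac1{1+s+t}=\frac s{1+s}\cdot\frac t{1+t}\cdot\frac{2+s+t}{1+s+t}.$$
This is at most twice the product of the marginal probabilities. The same bound is trivial if $y=x$ or $y'=x$. Hence $\mathbb EZ^2\le\lambda+2\lambda^2$. Finally, $(\mathbb EZ)^2/\mathbb EZ^2\le\Pr[Z>0]\le\mathbb EZ$. ∎

We use the following form of noisy binary search. It is [GP23, Theorem 1.1] with target $1/4$ and tolerance $1/12$.

> Given coins with biases $1=g_0\ge g_1\ge\dots\ge g_{J+1}=0$ and $\eta<1/2$, one can find $j$ with $g_j>1/6$ and $g_{j+1}<1/3$, with probability $1-\eta$, using $O(\log(J+2)+\log(1/\eta))$ flips.

**Lemma 8.** Let $p(x)>0$ and let $1\le r_-\le r_+$ be given. Let $\operatorname{clip}$ denote projection onto $[r_-,r_+]$. Put $\bar r=\operatorname{clip}(r(x))$ and $H=\log\log(4r_+/r_-)$.

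1. For any integer $m\ge1$, $O(H+m)$ queries give $\hat r>0$ with $\mathbb E\min\{1,(\hat r/\bar r-1)^2\}=O(1/m)$.
2. For $\delta,\eta\in(0,1/2)$, $O(H+\delta^{-2}\log(1/\eta))$ queries give $\hat r\in(1\pm\delta)\bar r$ with probability $1-\eta$.

*Proof.* Let $J=\lceil\log(r_+/r_-)\rceil$ and $R_j=2^jr_-$. Run noisy binary search with $g_j=g(1/R_j)$ for $1\le j\le J$. Suppose it succeeds and returns $j$. Put $\lambda=r(x)/R_j$. Lemma 7 gives two facts.

- Either $j=0$ or $\lambda>1/6$. Since $r_+\ge R_J/2$, in both cases $\bar r\ge R_j/6$.
- Either $j=J$ or $\lambda<2$. In both cases $\bar r=\operatorname{clip}(R_j\min\{\lambda,4\})$.

Let $\bar Z$ be the mean of $m$ independent experiments with $\alpha=1/R_j$. Output
$$\hat r=\operatorname{clip}(R_j\min\{\bar Z,4\}).$$
We can stop once the total count reaches $4m$, so this takes at most $5m$ queries.

We have $\mathbb E(\min\{\bar Z,4\}-\min\{\lambda,4\})^2=O(1/m)$. For $\lambda\le8$ this follows from the variance bound. For $\lambda>8$ it follows from Chebyshev's inequality, which gives $\Pr[\bar Z<4]\le5/m$. The two facts now imply $\mathbb E(\hat r/\bar r-1)^2=O(1/m)$, given that the search succeeded.

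For part 1, run the search with failure probability $1/(3m)$. For part 2, run it with failure probability $\eta/2$. Then take the median of $O(\log(1/\eta))$ outputs, each with $m=O(\delta^{-2})$. ∎

By (1) and Lemmas 5, 6 and 8, we can estimate $p(x)$ within a factor $1\pm\delta$ using $O(\log\log N+1/(\kappa\delta^2))$ queries, for all $x$ outside a set of mass $2\kappa$. The bound in [AFL26] is $O(\log\log N)+\tilde O(1/(\kappa\delta^2)+1/\delta^5)$.

## 3. Equivalence and identity testing

Given $\varepsilon\in(0,1]$, let $J=\lceil\log(2/\varepsilon)\rceil$. For $1\le j\le J$ put
$$\delta_j=2^{-j},\quad \omega_j=\min\{j,J+1-j\}^2,\quad \beta_j=\frac{\varepsilon}{16\delta_j\omega_j},\quad n_j=\Big\lceil\frac6{\beta_j}\Big\rceil,\quad \eta_j=\frac1{200n_j\omega_j}.$$

**Lemma 9 (work investment).** If $X\in[0,1]$ and $\mathbb EX\ge\varepsilon$, then $\Pr[X\ge\delta_j]\ge\beta_j$ for some $j$. Moreover,
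$$\sum_jn_j\eta_j\le\frac1{50},\qquad\sum_jn_j=O(1/\varepsilon),\qquad\sum_jn_j\delta_j^{-2}\log^2(1/\eta_j)=O(1/\varepsilon^2).$$

*Proof.* We have $\sum_j1/\omega_j<4$, which bounds the first sum. If no such $j$ existed, then $\mathbb EX\le2^{-J}+\sum_j2\delta_j\beta_j<\varepsilon$.

Write $i=J+1-j$. Then $\beta_j<1/4$, $n_j=O(2^i\omega_j)$ and $\log(1/\eta_j)=O(i)$. The last two sums are therefore $O(2^J\sum_j2^{-j}j^2)$ and $O(4^J\sum_i2^{-i}i^4)$. ∎

**The tester.** For each $j$, draw $n_j$ points $x\sim p$. Put $\delta=\delta_j$ and $\kappa=\beta_j/4$. Process each point as follows, making every estimate with relative accuracy $\delta/20$ and failure probability $\eta_j$.

1. Estimate $c_p(x)$ with threshold $\kappa$. If $\hat c_p=0$, skip this point.
2. Estimate $c_q(x)$ with threshold $\kappa/4$. Reject if $\hat c_q<(1-\delta/4)\hat c_p$.
3. Estimate $r_p(x)$ and $r_q(x)$ by Lemma 8(2) with range $[1,N]$. Reject if $\hat r_p<(1-\delta/4)\hat r_q$.

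Accept if no point causes rejection. Step 3 is reached only if $\hat c_q>0$, which implies $q(x)>0$.

*Proof of the upper bounds in Theorem 1.* With probability at least $1-4/50$, every estimate meets its guarantee. Assume this happens.

Suppose $p=q$. A point that is not skipped has $\hat c_p\ge\kappa/3$, and hence $c_q(x)=c_p(x)\ge\kappa/4$. All four estimates are then accurate, so the tester accepts.

Suppose $d(p,q)\ge\varepsilon$. For $x\sim p$, the variable $X=(1-q(x)/p(x))_+$ has mean $d(p,q)$. By Lemmas 9 and 5, for some $j$,
$$\Pr_{x\sim p}\big[q(x)\le(1-\delta_j)p(x)\text{ and }c_p(x)\ge\beta_j/4\big]\ge\beta_j/2.$$
Such a point is drawn at level $j$ with probability at least $1-e^{-3}$, and it is not skipped. If $q(x)=0$, step 2 rejects. Otherwise
$$\frac{q(x)}{p(x)}=\frac{c_q(x)}{c_p(x)}\cdot\frac{r_p(x)}{r_q(x)}.$$
One of the two factors is at most $1-\delta/2$, so step 2 or step 3 rejects.

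When $p=q$, Lemmas 5, 6 and 8 bound the expected cost of a level-$j$ point by
$$O\big(\log\log N+\delta_j^{-2}\log(1/\eta_j)\log(1/\beta_j)\big).$$
Since $\beta_j\ge\eta_j$, Lemma 9 bounds the expected total by $O(\log\log N/\varepsilon+1/\varepsilon^2)$. Stop and reject if the cost exceeds ten times this bound. This adds at most $1/10$ to the error when $p=q$, and nothing otherwise.

If $q$ is known, simulate its oracle and use the exact value of $r_q(x)$. Estimate $r_p(x)$ with range $[\max\{1,r_q(x)/2\},\,r_q(x)]$, so that $H=O(1)$. Clipping to this range preserves both the condition $r_p=r_q$ and the condition $r_p\le(1-\delta/2)r_q$. The same proof gives $O(1/\varepsilon^2)$ queries. ∎

## 4. Distance estimation and tolerant testing

Let $f(a,b)=|a-b|/(a+b)$ for $a,b\ge0$, with $f(0,0)=0$. Put $\mu=(p+q)/2$ and $\varphi(x)=f(p(x),q(x))$. Then $d(p,q)=\mathbb E_{x\sim\mu}\varphi(x)$.

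For $a+b>0$ we have
$$(a+b)\big(f(a',b')-f(a,b)\big)=f(a',b')(a+b-a'-b')+|a'-b'|-|a-b|.$$
Since $f$ takes values in $[0,1]$, it follows that
$$|f(a',b')-f(a,b)|\le2\min\Big\{1,\frac{|a'-a|}{a+b}\Big\}+2\min\Big\{1,\frac{|b'-b|}{a+b}\Big\}.\tag{2}$$

**Lemma 10.** For each integer $m\ge2$ there is a randomized estimator $\varphi_m(x)\in[0,1]$ with
$$\mathbb E_{x\sim\mu}\,\mathbb E(\varphi_m(x)-\varphi(x))^2=O\Big(\frac{\log m}m\Big).$$
It uses $O(m+\log\log N)$ queries, or $O(m)$ queries if $q$ is known.

*Proof.* Fix $x$ and drop it from the notation. Let $\hat c$ be the fraction of heads in $m$ flips of its coin under $p$. Set $\hat p=0$ if $\hat c=0$. Otherwise set $\hat p=\hat c/\hat r$, with $\hat r$ from Lemma 8(1). Put $\bar p=c/\bar r$, or $\bar p=0$ if $p(x)=0$.

We claim that for every positive $w\ge\bar p$,
$$\mathbb E\min\Big\{1,\frac{|\hat p-\bar p|}w\Big\}^2=O\Big(\frac1m+\frac{\bar p}w\min\Big\{1,\frac1{mc}\Big\}\Big).\tag{3}$$
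The left side vanishes if $c=0$. Otherwise let $U=\hat c/c$ and $V=\hat r/\bar r$, imagining that $\hat r$ is always computed. Then $\hat p=\bar p\,U/V$. If $|V-1|\le1/2$, then $|U/V-1|\le2|U-1|+2|V-1|$. So in all cases
$$\min\{1,|\hat p-\bar p|/w\}\le\min\{1,2(\bar p/w)|U-1|\}+2\min\{1,|V-1|\}.$$
The second term has mean square $O(1/m)$. The square of the first term is at most $2(\bar p/w)|U-1|$, and also at most $4(\bar p/w)(U-1)^2$. Since $\mathbb E|U-1|\le2$ and $\mathbb E(U-1)^2\le1/(mc)$, (3) follows.

*Both distributions unknown.* Use the range $[1,N]$, so that $\bar p=p$. Compute $\hat q$ in the same way and output $f(\hat p,\hat q)$. Apply (2), and apply (3) to each distribution with $w=p+q=2\mu$. Averaging over $x\sim\mu$ and using Lemma 5 gives the claim.

*Known $q$.* If $q(x)=0$, output 1, which is exact. Otherwise use
$$r_-=\max\{1,1/(m^2q)\},\qquad r_+=m/q,$$
and output $f(\hat p,q)$. Since $r_+/r_-\le m^3$, the cost is $O(m)$.

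Let $\theta=p/(p+q)$ and $\bar\theta=\bar p/(\bar p+q)$, with $\bar\theta=1$ if $q(x)=0$. They differ only in the following cases.

- If $r>r_+$, then $p\le\bar p\le q/m$. Both $\theta$ and $\bar\theta$ are at most $1/m$.
- If $r<r_-$ and $c\ge1/m$, then $p\ge\bar p=cm^2q\ge mq$. Both are at least $1-1/m$.
- If $r<r_-$ and $c<1/m$, then $\mu|\theta-\bar\theta|\le\mu\theta=p/2$. These points have total $p$-mass at most $2/m$.

Hence $\mathbb E_\mu|\theta-\bar\theta|=O(1/m)$. Use (2) and (3) with $w=\bar p+q$, together with $(f(\bar p,q)-f(p,q))^2\le2|\theta-\bar\theta|$. The mean squared error at $x$ is then
$$O\big(1/m+\theta\min\{1,1/(mc)\}+|\theta-\bar\theta|\big).$$
Average over $x\sim\mu$ and apply Lemma 5. ∎

*Proof of Theorem 2(a).* Write $d=d(p,q)$. Fix $0<\xi\le\tau\le1$ and set
$$L=\log(2/\xi),\qquad s=\lceil\log(\tau/\xi^2)\rceil,\qquad m_\ell=2^\ell\lceil2L^2/\tau\rceil\quad(0\le\ell\le s).$$
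Both $s$ and $\log m_\ell$ are $O(L)$. By Lemma 10, $\varphi_{m_\ell}$ has mean squared error $O(2^{-\ell}\tau/L)$.

Let $Y_0$ be the average of $\varphi_{m_0}(x)$ over $2^s$ independent points $x\sim\mu$. For $1\le\ell\le s$, let $Y_\ell$ be the average of $\varphi_{m_\ell}(x)-\varphi_{m_{\ell-1}}(x)$ over $2^{s-\ell}$ fresh points. Output $\hat d=\sum_\ell Y_\ell$.

The expectations telescope, so the squared bias is $O(2^{-s}\tau)=O(\xi^2)$. For $\ell\ge1$ we have $\operatorname{Var}Y_\ell=O(2^{-s}\tau/L)=O(\xi^2/L)$. Since $\mathbb E_\mu\varphi^2\le d$, we have $\operatorname{Var}Y_0=O(2^{-s}(d+\tau))$. Therefore
$$\mathbb E(\hat d-d)^2=O\big(\xi^2(1+d/\tau)\big).\tag{4}$$
The number of queries is
$$\sum_{\ell=0}^s2^{s-\ell}\,O(m_\ell+\log\log N)=O\big((L^3+\tau\log\log N)/\xi^2\big).$$
The $\log\log N$ term is absent if $q$ is known.

For estimation, take $\tau=1$ and let $\xi$ be a small constant times $\varepsilon$.

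For tolerant testing, take $\tau=\varepsilon_2$, let $\xi$ be a small constant times $\Delta$, and compare $\hat d$ with $(\varepsilon_1+\varepsilon_2)/2$. Under the promise, $d$ is at distance at least $(\Delta/2)\max\{1,d/\varepsilon_2\}$ from this threshold. In both cases, (4) and Markov's inequality finish the proof. ∎

## 5. Lower bounds

Let $p_t$ put mass $1/2+t$ on the point 1 and spread the rest uniformly. Take $q=p_0$ and $p\in\{p_{\varepsilon_1},p_{\varepsilon_2}\}$. On any query, the two answer distributions have likelihood ratios $1\pm O(\Delta)$, and hence KL divergence $O(\Delta^2)$. The chain rule and Pinsker's inequality give the bound $\Omega(1/\Delta^2)$.

This also covers bounded $N$. From now on $N$ is large, and $o(1)$ refers to $N\to\infty$.

### 5.1 The hard instance

Let $K=\lceil(\log N)^{1/4}\rceil$ and $D=2K+1$. Partition $[N]$ into blocks $B_1,\dots,B_K$ whose sizes differ by at most one. For $(b,h)\in[K]^2$ define the *window*
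$$I_{b,h}=[K^{Dt},K^{D(t+1)}),\qquad t=(b-1)K+h-1.$$
In lexicographic order, these windows partition $[1,K^{DK^2})$. Note that $K^{DK^2}=N^{o(1)}$.

Given $\rho\in[0,1]$, each block $b$ has the following independent hidden parameters:

- a uniform $h_b\in[K]$;
- a bit $z_b\sim\mathrm{Ber}(\rho)$;
- signs $\sigma_{b,1},\dots,\sigma_{b,2K}$, uniform subject to $\sigma_{b,2k}=-\sigma_{b,2k-1}$ for each *pair* $\{2k-1,2k\}$.

Let $a_b$ be the left endpoint of $I_{b,h_b}$. Define *levels* $W_{b,j}=a_bK^j$ for $j\in[2K]$. In lexicographic order of $(b,j)$, each level is at least $K$ times the previous one.

Each point $i\in B_b$ independently receives a *label*. It is $j\in[2K]$ with probability $\pi_b(j)=1/(2KW_{b,j})$, and it is 0 with the remaining probability $\pi_b(0)$. A point with label 0 has weights $u_i=v_i=1$. A point with label $j\ge1$ has weights
$$u_i=1+W_{b,j},\qquad v_i=1+(1+z_b\sigma_{b,j}/2)\,W_{b,j}.$$
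Both lie in $[W_{b,j}/2,\,2W_{b,j}]$. Let $p\propto u$ and $q\propto v$.

Given the hidden parameters,
$$\mathbb Eu_i=\mathbb Ev_i=2,\qquad\mathbb E|u_i-v_i|=z_b/2,\qquad1-\pi_b(0)\le1/W_{b,1}\le1/K.\tag{5}$$
All weights are $N^{o(1)}$, so $\sum u_i$, $\sum v_i$ and $\sum|u_i-v_i|$ have conditional standard deviation at most $N^{1/2+o(1)}$. The average of the $z_b$ has standard deviation at most $K^{-1/2}$. By Chebyshev's inequality, with probability $1-o(1)$,
$$|d(p,q)-\rho/8|\le K^{-1/3}.\tag{6}$$
If $\rho=0$, then $p=q$ always.

### 5.2 One query can be simulated by one comparison

In the *search game*, a player makes probes $(b,h)$. A probe reveals whether $h_b$ is less than, equal to, or greater than $h$. On equality, block $b$ is *opened* and $z_b$ is revealed too.

**Proposition 11.** For every tester making at most $T$ queries there is a player making at most $T$ probes such that, for every $\rho$, their acceptance probabilities differ by $O(T/\sqrt K)$. If the queries come in $k$ batches, so do the probes.

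*Proof.* Assume $T\le\sqrt K$, since otherwise there is nothing to prove. We may assume the tester makes exactly $T$ queries. Relative to a query set $S$, call block $b$

- *light* if $|S|\ge a_bK^D$, in which case all its levels are at most $|S|/K$;
- *heavy* if $|S|<a_b$, in which case all its levels exceed $K|S|$;
- *hit* if $|S|\in I_{b,h_b}$.

Every block after a heavy block is heavy. A block is *opened* as soon as a query hits it.

Fix the hidden parameters and the tester's random bits. We pass through three oracles. Each maintains a set of *exposed* points with known labels. The tester sees only the answers. Let $S_t$ be the $t$th query set, and let $w^t\in\{u,v\}$ be the weight vector queried.

**Oracle 0** is the true oracle, with bookkeeping. Query $t$ has two steps.

1. Expose all points of $S_t$ in blocks that are not light.
2. Return $x_t\in S_t$ with probability proportional to $w^t_{x_t}$, and expose it.

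**Oracle 1** generates labels only when it exposes them. In step 1 it draws new labels from $\pi_b$. In step 2 it sets $\bar w_i=w^t_i$ for exposed points and $\bar w_i=2$ for unexposed points. It returns $x_t\in S_t$ with probability $\bar w_{x_t}/M_t$, where
$$M_t=\sum_{i\in S_t}\bar w_i\ge|S_t|.$$
If $x_t\in B_b$ was unexposed, it is exposed and receives label $j$ with probability $\pi_b(j)w^t(b,j)/2$. Here $w^t(b,j)$ is the weight corresponding to that label. These probabilities sum to 1 by (5).

*Oracles 0 and 1 are close.* A transcript records all answers and exposed labels. Let $F$ be its final exposed set, and let $\Pi$ be the product of the prior probabilities of the labels on $F$. Under the two oracles, the transcript has probabilities
$$P_1=\Pi\prod_t\frac{w^t_{x_t}}{M_t},\qquad P_0=\Pi\;\mathbb E\prod_t\frac{w^t_{x_t}}{\sum_{i\in S_t}w^t_i}.$$
The expectation is over independent prior labels outside $F$. The function $(y_1,\dots,y_T)\mapsto1/\prod_t y_t$ is convex on the positive orthant. Jensen's inequality gives
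$$P_0\ge\Pi\prod_t\frac{w^t_{x_t}}{M'_t},\qquad M'_t=\sum_{i\in S_t\cap F}w^t_i+2|S_t\setminus F|.$$
Hence, with expectations taken under Oracle 1,
$$\mathrm{KL}(P_1\|P_0)\le\sum_t\mathbb E\ln\frac{M'_t}{M_t}\le\sum_t\mathbb E\frac{M'_t-M_t}{M_t}.$$

The difference $M'_t-M_t$ is the sum of $w_i^t-2$ over the points of $S_t$ that become exposed after step 1 of query $t$. These points are of two kinds.

- Points exposed in step 1 of a later query have prior labels. Their contribution has mean zero given the earlier history, and that history determines $M_t$.
- At most $T$ points are exposed in a step 2. Each lies in a block that is light for $S_t$, so its weight is at most $2|S_t|/K\le2M_t/K$.

Thus $\mathrm{KL}(P_1\|P_0)\le2T^2/K$. By Pinsker's inequality, the transcript distributions are within total variation distance $T/\sqrt K$.

**Oracle 2.** Call a point *marked* if it is exposed and has a nonzero label. The *top points* of $S$ are its marked points with lexicographically largest (block, label). Oracle 2 makes three changes to Oracle 1.

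- **(a)** In step 1, newly exposed points of heavy blocks receive label 0.
- **(b)** In step 2, if the top points exist and lie in an unopened heavy block, return one of them uniformly. Otherwise proceed as Oracle 1 does, but use $\bar w_i=1$ for marked points of unopened blocks.
- **(c)** An unexposed answer in block $b$ receives label 0 with probability $1/2$, and label $j\ge1$ with probability $(1+\zeta\sigma_{b,j})/(4K)$. Here $\zeta=0$ for a query to $p$, and $\zeta=z_b/2$ for a query to $q$.

*Oracles 1 and 2 are close.* Couple them until they first disagree. It suffices to sum the total variation distances between their transitions, averaged over histories of Oracle 2.

By (5), change (a) costs at most $|S|\cdot1/(K|S|)=1/K$ per query. For (c), Oracle 1 gives label $j\ge1$ probability $(1+\zeta\sigma_{b,j})/(4K)+\pi_b(j)/2$. So this change also costs at most $1/K$.

For (b), note that Oracle 2 marks at most $T$ points in total during step 2. Any point it marks during step 1 lies in a block hit by that query. Define
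$$Y=\sum_{s=1}^T\frac{\text{sum of the levels of the points marked in step 1 of query }s}{|S_s|}.$$
Since $\sum_{j\ge1}\pi_b(j)W_{b,j}=1$, we have $\mathbb EY\le T$.

First suppose the top points have level $W$ and lie in an unopened heavy block $b$. They have equal weights, each at least $W/2$. The other points of $S$ fall into three groups.

- Unmarked points have total $\bar w$-weight at most $2|S|\le2W/K$.
- Non-top points marked in a step 2 have total weight at most $2TW/K$.
- A point marked in step 1 of query $s$ lies in an opened block $b'<b$. Hence $|S_s|<a_{b'}K^D\le a_b\le W/K$. These points have total weight at most $2YW/K$.

So Oracle 1 returns a non-top point with probability at most $4(1+T+Y)/K$.

Now consider the other case of (b). Let $M$ be Oracle 1's normalizer, and let $i\in S$ be a marked point of an unopened block. If that block is light, then $\bar w_i\le2|S|/K\le2M/K$. If it is heavy, the top points also lie in a heavy block. That block must be opened, so it is strictly later, and $\bar w_i\le4M/K$. There are at most $T$ such points $i$. Lowering their weights therefore changes the answer distribution by at most $4T/K$.

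Summing over the queries, Oracles 1 and 2 are within total variation distance $O(T^2/K)$.

*A player can simulate Oracle 2.* Now let the signs be random again. On query $S$, the player probes the unique $(b,h)$ with $|S|\in I_{b,h}$. This determines whether $b$ is light, hit or heavy. All earlier blocks are light and all later ones are heavy. If $|S|$ lies beyond all windows, every block is light and no probe is needed. The probe depends only on $|S|$, so batches are preserved.

Beyond this classification, Oracle 2 uses the parameters of an unopened block only in (c). A nonzero label in (c) can be generated as follows. Choose a uniform pair, draw a sign $\chi$ of mean $\zeta$, and take the member $j$ of the pair with $\sigma_{b,j}=\chi$.

If the signs of this pair have not been used before, an equivalent procedure is to choose $j$ uniformly in the pair, draw $\chi$ independently, and then *define* $\sigma_{b,j}=\chi$. The player chooses $j$ and postpones drawing $\chi$. When the block is opened, the player knows $h_b$ and $z_b$. It then draws the postponed signs, and chooses the signs of all unused pairs uniformly.

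This simulation is exact unless some pair of an unopened block is chosen twice. That event has probability at most $T^2/K$. The total error is $O(T/\sqrt K+T^2/K)=O(T/\sqrt K)$. ∎

### 5.3 The search game is hard

*Proof of Theorem 2(b).* Let $\Delta\ge(\log N)^{-1/20}$, and suppose a tester makes $T$ queries. We may assume $T\le\Delta^{-2}\log\log N$, and hence $T=o(\sqrt K)$. Set
$$\rho_0=\max\{0,\,8(\varepsilon_1-\Delta/10)\},\qquad\rho_1=8(\varepsilon_2+\Delta/10)\le0.88.$$
Since $K^{-1/3}=o(\Delta)$, (6) shows that these give $d(p,q)\le\varepsilon_1$ and $d(p,q)\ge\varepsilon_2$ respectively, with probability $1-o(1)$. When $\rho_0=0$ we use $p=q$ instead of (6). By Proposition 11, some player with $T$ probes has acceptance probabilities under $\rho_0$ and $\rho_1$ that differ by at least $1/4$.

Let $G$ be the number of blocks it opens. Fix $z$ and the player's random bits. The player becomes a ternary decision tree of depth at most $T$ on a uniform $h\in[K]^K$. A leaf with $G$ opened blocks determines $G$ coordinates of $h$, so it has probability at most $K^{-G}$. The entropy of the leaf is at most $T\log3$. Hence, for every $\rho$,
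$$\mathbb E[G]\,\log K\le T\log3.$$

Now fix $h$ and the random bits instead. The player adaptively reads $G$ independent $\mathrm{Ber}(\rho)$ bits. By the chain rule and convexity, the KL divergence between its views under $\rho_0$ and $\rho_1$ is at most
$$\mathbb E_{\rho_0}[G]\cdot\frac{(\rho_1-\rho_0)^2}{\rho_1(1-\rho_1)}=O\!\left(\frac{T}{\log K}\cdot\frac{\Delta^2}{\varepsilon_2}\right).$$
By Pinsker's inequality this must be $\Omega(1)$. Since $\log K\ge\frac14\log\log N$, we get $T=\Omega(\varepsilon_2\log\log N/\Delta^2)$. ∎

*Proof of the lower bounds in Theorem 1.* Apply Theorem 2(b) with $\varepsilon_1=0$ and $\varepsilon_2=\varepsilon$. In the remaining range $\varepsilon<(\log N)^{-1/20}$, we have $\log\log N/\varepsilon=O(1/\varepsilon^2)$, so the bound $\Omega(1/\varepsilon^2)$ suffices. ∎

*Proof of Theorem 4.* We may assume the number of queries is $T\le(\log N)^{1/10}=o(\sqrt K)$. As above, we obtain a player with $k$ batches and advantage $1/4$. Until it opens a block, its view does not depend on $\rho$. So it opens a block with probability at least $1/4$.

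Given the player's view, each $h_b$ is uniform on an interval of candidates. A batch with $t\ge1$ probes to block $b$ splits this interval into at most $2t+1\le3t$ parts. The interval therefore shrinks by a factor of at least $K^{1/k}$ with probability at most $3t/K^{1/k}$.

An opened block has gone from $K$ candidates to one, so it has shrunk by such a factor in some batch. A union bound gives $1/4\le3T/K^{1/k}$, which proves the theorem. ∎

## 6. Monotonicity

Let $\gamma=\varepsilon/4$ and $\Lambda=\ln(1+1/\gamma)$. For $y<x$ in $[N]$, define
$$\psi(y,x)=\frac1{x-y+\gamma x}.$$
Comparison with an integral gives $\sum_{y<x}\psi(y,x)\le\Lambda$ for each $x$.

An *inversion* of $A\subseteq[N]$ is a pair $y<x$ with $y\notin A$ and $x\in A$. Let $V(A)$ be the total $\psi$-weight of the inversions.

**Lemma 12.** If $|A|=a$, then $|A\setminus[a]|\le4V(A)+2\gamma a$.

*Proof.* Match the points $x\in A\setminus[a]$ bijectively with the points $y\in[a]\setminus A$. Call a matched pair *long* if $x-y\ge\gamma x$. Any other matched pair satisfies $a<x<a/(1-\gamma)\le(1+2\gamma)a$. So at most $2\gamma a$ matched pairs are not long.

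Fix a long pair $(y,x)$. For each integer $z\in(y,x]$, charge the inversion $(y,z)$ if $z\in A$, and the inversion $(z,x)$ otherwise. These $x-y$ inversions are distinct. Each has weight at least $1/(x-y+\gamma x)$, so their total weight is at least $1/2$.

An inversion can be charged only by a matched pair containing one of its endpoints, and hence at most twice. So there are at most $4V(A)$ long pairs. ∎

*Proof of Theorem 3.* In one trial, draw $x\sim p$ and choose $y<x$ with probability $\psi(y,x)/\Lambda$. Let $X=(1-p(y)/p(x))_+$. With the remaining probability, choose no pair and let $X=0$.

Put $A_t=\{i:p(i)>t\}$. Then
$$\Lambda\,\mathbb EX=\sum_{y<x}\psi(y,x)\,(p(x)-p(y))_+=\int_0^\infty V(A_t)\,dt.$$
The decreasing rearrangement $p^\downarrow$ is a monotone distribution whose level sets are $[\,|A_t|\,]$. Since $\int_0^\infty|A_t|\,dt=1$, Lemma 12 gives
$$d(p,p^\downarrow)=\int_0^\infty\big|A_t\setminus[\,|A_t|\,]\big|\,dt\le4\Lambda\,\mathbb EX+\varepsilon/2.$$
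So if $p$ is $\varepsilon$-far from monotone, then $\mathbb EX\ge\varepsilon':=\varepsilon/(8\Lambda)$.

If $p$ is monotone, the query $\{y,x\}$ returns $x$ with probability at most $1/2$. If $X\ge\delta>0$, it returns $x$ with probability $1/(2-X)\ge1/2+\delta/4$.

Use the parameters of Lemma 9 for $\varepsilon'$. For each $j$, run $n_j$ trials and query each resulting pair $O(\delta_j^{-2}\log(1/\eta_j))$ times. Reject if, for some pair, the fraction of answers equal to $x$ exceeds $1/2+\delta_j/8$.

By Hoeffding's inequality, with probability at least $49/50$ every empirical fraction is within $\delta_j/10$ of its mean. In that case a monotone $p$ is accepted. If $p$ is far from monotone, then with probability at least $1-e^{-6}$ some level-$j$ trial has $X\ge\delta_j$, and an accurate estimate for it causes rejection. By Lemma 9, the total cost is $O(\varepsilon'^{-2})=O(\varepsilon^{-2}\log^2(2/\varepsilon))$. ∎

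## 7. Remaining gaps

Theorem 1 is tight up to constants. We do not know whether the factor $\log^3(2/\Delta)$ in the $N$-independent term of Theorem 2, or the factor $\log^2(2/\varepsilon)$ in Theorem 3, can be removed.
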